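\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\theconjecture}{\Alph{conjecture}}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}

\begin{document}

\title[Bicliques and antiferromagnets]{Bicliques maximize the antiferromagnetic Potts model, but not every antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $K_{d,d}$ maximizes the normalized partition function of the antiferromagnetic Potts model among $d$-regular graphs, for every degree, number of colours and temperature. This was conjectured by Davies, Jenssen, Perkins and Roberts. The theorem extends to irregular graphs, colour-dependent interactions and arbitrary external fields, and we determine the equality cases at positive temperature.

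We also disprove two conjectures that would have explained the extremality of $K_{d,d}$. Sah, Sawhney, Stoner and Zhao conjectured that it holds for every spin model with at most one positive eigenvalue. We show that this fails even for regular graphs, by a factor polynomial in $d$ per vertex. Zhao conjectured that the bipartite double cover of a graph has at least as many proper $q$-colourings as two disjoint copies of the graph. We show that this fails for every $q\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and simple, and $d_v$ is the degree of a vertex $v$. A \emph{model} is a symmetric nonnegative matrix $H$ indexed by a finite set $\Omega$ of spins. Given weights $\lambda_v\colon\Omega\to[0,\infty)$ for $v\in V(G)$, its partition function is
\[
 Z_G(\lambda)=\sum_{\sigma\in\Omega^{V(G)}}\ \prod_{v\in V(G)}\lambda_v(\sigma_v)\prod_{uv\in E(G)}H(\sigma_u,\sigma_v).
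\]
We write $\hom(G,H)$ for this sum when all weights equal $1$. The $q$-state \emph{Potts model} at inverse temperature $\beta$ has $\Omega=[q]$, diagonal entries $e^{-\beta}$ and off-diagonal entries $1$. For this model we write $Z_G^q(\beta)=\hom(G,H)$. The antiferromagnetic range is $\beta>0$, and $Z_G^q(\infty)$ is the number of proper $q$-colourings of $G$.

\subsection{Three conjectures and what was known}

Galvin and Tetali \cite{GT} conjectured that $K_{d,d}$ has the largest normalized number of proper $q$-colourings among $d$-regular graphs. Davies, Jenssen, Perkins and Roberts \cite{DJPR} proved this for $d=3$ by working at all temperatures, and proposed the following as part of their Conjecture~1.

\begin{conjecture}[\cite{DJPR}]\label{c:potts}
For every $d$-regular graph $G$, every $q\ge2$ and every $\beta>0$,
\begin{equation}\label{e:potts}
 Z_G^q(\beta)^{1/|V(G)|}\le Z_{K_{d,d}}^q(\beta)^{1/(2d)}.
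\end{equation}
\end{conjecture}

This was known for bipartite $G$ (Galvin \cite{Gal}), for $q=2$ (Zhao \cite{Zhao}), for $d\le3$ \cite{DJPR}, and for $d=4$ and $q\ge5$ (Davies \cite{Dav}). The proofs for $d=3,4$ are computer-assisted. Sah, Sawhney, Stoner and Zhao \cite{SSSZ} proved \eqref{e:potts} for triangle-free $G$. They also proved it for all $G$ at $\beta=\infty$, which settled the Galvin--Tetali conjecture. They described the model with off-diagonal entries $1$ and arbitrary diagonal entries in $[0,1]$ as ``just out of reach'' of their methods.

A general model is called \emph{antiferromagnetic} if it has at most one positive eigenvalue, counted with multiplicity.

\begin{conjecture}[{\cite[Conjecture 1.16]{SSSZ}}]\label{c:sssz}
For every antiferromagnetic $H$ and every graph $G$ without isolated vertices,
\begin{equation}\label{e:sssz}
 \hom(G,H)\le\prod_{uv\in E(G)}\hom(K_{d_u,d_v},H)^{1/(d_ud_v)}.
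\end{equation}
In particular, $\hom(G,H)^{1/|V(G)|}\le\hom(K_{d,d},H)^{1/(2d)}$ if $G$ is $d$-regular.
\end{conjecture}

The \emph{bipartite double cover} $G\times K_2$ has vertex set $V(G)\times\{0,1\}$, with $(u,i)$ adjacent to $(v,1-i)$ whenever $uv\in E(G)$.

\begin{conjecture}[{\cite[Conjecture 5.1]{Zhao}}]\label{c:zhao}
For every graph $G$ and every $q$,
\[
 \hom(G,K_q)^2\le\hom(G\times K_2,K_q).
\]
\end{conjecture}

Conjecture~\ref{c:sssz} was proved in \cite{SSSZ} for triangle-free $G$, for two-spin models, and for complete graphs $H$ with some vertices looped. Zhao \cite{Zhao} proved Conjecture~\ref{c:zhao} when $q$ is large in terms of $G$. Lee, Oh and Seo \cite{LOS} proved both conjectures for further classes of graphs $G$, including cliques. Recently Lee and Seo \cite{LS} proved the companion lower bound
\[
 \hom(G,H)\ge\prod_{v}\hom(K_{d_v+1},H)^{1/(d_v+1)}
\]
for all antiferromagnetic $H$. They list Conjecture~\ref{c:sssz} as open.

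\subsection{Results}

We settle all three conjectures: the first is true and the other two are false.

For weights $\mu,\nu$ on $\Omega$, let
\[
 Z_{a,b}(\mu,\nu)=\sum_{x\in\Omega^a}\sum_{y\in\Omega^b}\ \prod_{i}\mu(x_i)\prod_j\nu(y_j)\prod_{i,j}H(x_i,y_j).
\]
This is the partition function of $K_{a,b}$ with $a$ vertices of weight $\mu$ and $b$ vertices of weight $\nu$.

\begin{theorem}\label{t:main}
Let $H(x,y)=1$ for $x\ne y$, and let $H(x,x)=t_x\in[0,1]$ for each $x\in\Omega$. For every graph $G$ without isolated vertices and all nonnegative weights $(\lambda_v)$,
\begin{equation}\label{e:main}
 Z_G(\lambda)\le\prod_{uv\in E(G)}Z_{d_v,d_u}(\lambda_u,\lambda_v)^{1/(d_ud_v)}.
\end{equation}
Suppose moreover that $|\Omega|\ge2$, that $0<t_x<1$ for all $x$, and that all weights are positive. Then equality holds if and only if every component of $G$ is complete bipartite and vertices on the same side of a component have proportional weights.
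\end{theorem}

\begin{corollary}
Conjecture~\ref{c:potts} holds for all $d\ge1$, $q\ge2$ and $0<\beta<\infty$. Equality holds if and only if $G$ is a disjoint union of copies of $K_{d,d}$.
\end{corollary}

Together with \cite{LS}, this determines both extremes of the antiferromagnetic Potts free energy on regular graphs.

\begin{theorem}\label{t:sssz}
There is a constant $c>0$ with the following property. For every sufficiently large $d$ there are a $d$-regular graph $G$ and an antiferromagnetic model $H$ with positive entries such that
\[
 \hom(G,H)^{1/|V(G)|}\ge c\,d^{1/120}\,\hom(K_{d,d},H)^{1/(2d)}.
\]
In particular, Conjecture~\ref{c:sssz} is false even for regular graphs.
\end{theorem}

For irregular graphs, \eqref{e:sssz} already fails on six vertices (Proposition~\ref{p:small}).

\begin{theorem}\label{t:zhao}
For every $q\ge3$ and every $\beta\in(0,\infty]$ there are connected graphs $G$ of arbitrarily large girth with
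\[
 Z_G^q(\beta)^2>\tfrac32\,Z_{G\times K_2}^q(\beta).
\]
In particular, Conjecture~\ref{c:zhao} is false for every $q\ge3$.
\end{theorem}

The range of $q$ is best possible, since $Z_G^2(\beta)^2\le Z_{G\times K_2}^2(\beta)$ for $\beta>0$ \cite{Zhao,SSSZ}.

Conjecture~1 of \cite{DJPR} also predicts an inequality for the internal energy, of which \eqref{e:potts} is the integrated form. Proposition~\ref{p:energy} shows that this stronger inequality is false. So \eqref{e:potts} holds although its spectral, double-cover and differential strengthenings all fail.

Throughout, $I$ and $J$ are identity and all-ones matrices. The remaining sections are independent of each other.

\section{Proof of Theorem \ref{t:main}}

We follow the induction scheme of \cite{SSSZ}: condition on the spin of a vertex $w$ of maximum degree, and compare the resulting bounds edge by edge. Lemma~\ref{l:norm} is a form of their local inequality for triangle-free graphs, and we include a proof. The difficulty lies in the edges inside $N(w)$. Our new step is to express the change of an edge factor through the gradient of a convex function. Monotonicity of that gradient (Lemma~\ref{l:mono}) and the asymmetric factorization \eqref{e:factor} then handle these edges.

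Both sides of \eqref{e:main} are continuous in the weights and in the $t_x$, so we assume that all of these are positive. Write $H_x=H(x,\cdot)$ and $|\mu|=\sum_x\mu(x)$. Products of functions on $\Omega$ are pointwise.

\subsection{Two lemmas}

For integers $a\ge2$ and $n\ge1$ and positive weights $\mu,\nu$, define
\begin{equation}\label{e:xi}
 \xi_{a,n}(x;\mu,\nu)=\frac{Z_{a-1,n}(\mu,\nu H_x)}{Z_{a,n}(\mu,\nu)^{(a-1)/a}}.
\end{equation}
Let $T$ be the linear map given by
\[
 (T\mu)(y)=\sum_{x\in\Omega}\mu(x)\prod_{j=1}^nH(x,y_j)\qquad(y\in\Omega^n).
\]
For fixed $\nu$, the function
\[
 \Phi(\mu):=Z_{a,n}(\mu,\nu)^{1/a}=\|T\mu\|_{L^a(\nu^{\otimes n})}
\]
is convex on the positive orthant. Since $\partial Z_{a,n}(\mu,\nu)/\partial\mu(x)=aZ_{a-1,n}(\mu,\nu H_x)$, we have
\begin{equation}\label{e:grad}
 \xi_{a,n}(x;\mu,\nu)=\frac{\partial\Phi}{\partial\mu(x)}(\mu).
\end{equation}

The next lemma is the only step in the proof of \eqref{e:main} that uses the form of $H$.

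\begin{lemma}\label{l:mono}
For every $x\in\Omega$ we have $\xi_{a,n}(x;\mu H_x,\nu)\le\xi_{a,n}(x;\mu,\nu)$.
\end{lemma}

\begin{proof}
The vector $\mu H_x$ is obtained from $\mu$ by multiplying the coordinate $x$ by $t_x\le1$ and leaving the other coordinates unchanged. The partial derivative of a convex function in one coordinate is nondecreasing in that coordinate. Now apply \eqref{e:grad}.
\end{proof}

\begin{lemma}\label{l:norm}
Let $a\ge2$ and $1\le n\le\Delta$ be integers, and let $\lambda,\mu,\nu$ be positive weights. Then
\[
 \big\|\xi_{a,n}(\,\cdot\,;\mu,\nu)^{1/n}\big\|_{L^\Delta(\lambda)}\le Z_{a,\Delta}(\lambda,\nu)^{1/(a\Delta)}.
\]
If $H$ is invertible and $|\Omega|\ge2$, then equality implies that $n=\Delta$ and that $\mu$ is proportional to $\lambda$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_{a,n}(\,\cdot\,;\mu,\nu)$, $\psi=\xi^{\Delta/n-1}$ and $S=\sum_x\lambda(x)\xi(x)^{\Delta/n}$. We must show that $S^a\le Z_{a,\Delta}(\lambda,\nu)$. By H\"older's inequality,
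\begin{equation}\label{e:h1}
 S=\sum_x\lambda(x)\psi(x)\xi(x)
 =\frac{\int T(\lambda\psi)\,(T\mu)^{a-1}\,d\nu^{\otimes n}}{\Phi(\mu)^{a-1}}
 \le\Phi(\lambda\psi).
\end{equation}

If $n=\Delta$, then $\psi=1$ and \eqref{e:h1} is the claim. Equality forces $T\lambda$ and $T\mu$ to be proportional. If $H$ is invertible, then the tensors $H_x^{\otimes n}$ are linearly independent. So $T$ is injective, and $\mu$ is proportional to $\lambda$.

Now let $n<\Delta$, and put $F(x_1,\dots,x_a)=\sum_y\nu(y)\prod_iH(x_i,y)$. Note that $\psi^{\Delta/(\Delta-n)}=\xi^{\Delta/n}$. By \eqref{e:h1} and H\"older's inequality with exponents $\Delta/(\Delta-n)$ and $\Delta/n$,
\[
 S^a\le Z_{a,n}(\lambda\psi,\nu)=\int\psi^{\otimes a}F^n\,d\lambda^{\otimes a}
 \le S^{a(1-n/\Delta)}\,Z_{a,\Delta}(\lambda,\nu)^{n/\Delta}.
\]
This rearranges to the claim. Equality would force $F$ to be a product of functions of the individual $x_i$. But for fixed $x_3,\dots,x_a$, the function $F$ is a matrix $HDH$ with $D$ positive and diagonal. This matrix has rank at least $2$ if $H$ is invertible and $|\Omega|\ge2$.
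\end{proof}

\subsection{The induction}

We now allow isolated vertices. Put
\[
 e_{uv}=Z_{d_v,d_u}(\lambda_u,\lambda_v)^{1/(d_ud_v)},\qquad
 \mathcal B(G,\lambda)=\prod_{v:\,d_v=0}|\lambda_v|\prod_{uv\in E(G)}e_{uv}.
\]
Here $e_{uv}=e_{vu}$, because $Z_{a,b}(\mu,\nu)=Z_{b,a}(\nu,\mu)$. We prove $Z_G(\lambda)\le\mathcal B(G,\lambda)$ by induction on $|V(G)|$. If $G$ has no edges, the two sides are equal.

Let $w$ have maximum degree $\Delta\ge1$, and write $\|\cdot\|$ for the norm of $L^\Delta(\lambda_w)$. For $x\in\Omega$ define weights on $G-w$ by $\lambda_v^x=\lambda_vH_x$ if $v\in N(w)$, and $\lambda^x_v=\lambda_v$ otherwise. By induction,
\begin{equation}\label{e:ind}
 Z_G(\lambda)=\sum_x\lambda_w(x)Z_{G-w}(\lambda^x)\le\sum_x\lambda_w(x)\,\mathcal B(G-w,\lambda^x).
\end{equation}
Let $e_{uv}^x$ be the factor of the edge $uv$ in $\mathcal B(G-w,\lambda^x)$. It equals $e_{uv}$ unless $uv$ has an end in $N(w)$.

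For each ordered pair $(v,u)$ with $v\in N(w)$ and $u\in N(v)\setminus\{w\}$, we will define a positive function $r_{v,u}$ on $\Omega$ such that
\begin{equation}\label{e:rnorm}
 \|r_{v,u}\|\le Z_{d_v,\Delta}(\lambda_w,\lambda_v)^{1/(d_v\Delta)}=e_{wv}.
\end{equation}
Consider an edge $uv$ of $G-w$ with $v\in N(w)$. If both ends lie in $N(w)$, choose either one as $v$. Write $a=d_v\ge2$, $b=d_u$, $\mu=\lambda_u$ and $\nu=\lambda_v$, so that $e_{uv}=Z_{a,b}(\mu,\nu)^{1/(ab)}$.

\medskip\noindent\emph{Case 1: $u\notin N(w)$.}
Here $e^x_{uv}=Z_{a-1,b}(\mu,\nu H_x)^{1/((a-1)b)}$. Set $r_{v,u}(x)=\xi_{a,b}(x;\mu,\nu)^{1/b}$. Lemma~\ref{l:norm} gives \eqref{e:rnorm}, and \eqref{e:xi} gives
\begin{equation}\label{e:one}
 e_{uv}^x/e_{uv}=r_{v,u}(x)^{1/(d_v-1)}.
\end{equation}

\medskip\noindent\emph{Case 2: $u\in N(w)$.}
Here $b\ge2$ and $e_{uv}^x=Z_{a-1,b-1}(\mu H_x,\nu H_x)^{1/((a-1)(b-1))}$. By \eqref{e:xi},
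\[
 \xi_{a,b-1}(x;\mu H_x,\nu)=\frac{Z_{a-1,b-1}(\mu H_x,\nu H_x)}{Z_{a,b-1}(\mu H_x,\nu)^{(a-1)/a}},
 \qquad
 \xi_{b,a}(x;\nu,\mu)=\frac{Z_{a,b-1}(\mu H_x,\nu)}{Z_{a,b}(\mu,\nu)^{(b-1)/b}}.
\]
Hence
\begin{equation}\label{e:factor}
 e_{uv}^x/e_{uv}=\xi_{a,b-1}(x;\mu H_x,\nu)^{\frac1{(a-1)(b-1)}}\ \xi_{b,a}(x;\nu,\mu)^{\frac1{a(b-1)}}.
\end{equation}
Set
\[
 r_{v,u}(x)=\xi_{a,b-1}(x;\mu,\nu)^{1/(b-1)},\qquad r_{u,v}(x)=\xi_{b,a}(x;\nu,\mu)^{1/a}.
\]
Since $b-1\le\Delta$ and $a\le\Delta$, Lemma~\ref{l:norm} gives \eqref{e:rnorm} for both $(v,u)$ and $(u,v)$. Applying Lemma~\ref{l:mono} to the first factor of \eqref{e:factor} gives
\begin{equation}\label{e:two}
 e_{uv}^x/e_{uv}\le r_{v,u}(x)^{1/(d_v-1)}\,r_{u,v}(x)^{1/(d_u-1)}.
\end{equation}

\medskip
Now define, for $v\in N(w)$,
\[
 R_v(x)=\begin{cases}\displaystyle\prod_{u\in N(v)\setminus\{w\}}r_{v,u}(x)^{1/(d_v-1)}&\text{if }d_v\ge2,\\[4mm]
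 |\lambda_vH_x|&\text{if }d_v=1.\end{cases}
\]
In the first case $\|R_v\|\le e_{wv}$, by \eqref{e:rnorm} and H\"older's inequality. In the second case $v$ is isolated in $G-w$, its factor in $\mathcal B(G-w,\lambda^x)$ is $R_v(x)$, and $\|R_v\|=Z_{1,\Delta}(\lambda_w,\lambda_v)^{1/\Delta}=e_{wv}$. Multiplying \eqref{e:one} and \eqref{e:two} over the edges gives
\[
 \frac{\mathcal B(G-w,\lambda^x)}{\mathcal B(G,\lambda)}\le\prod_{v\in N(w)}\frac{R_v(x)}{e_{wv}}.
\]
This product has exactly $\Delta$ factors. By \eqref{e:ind} and H\"older's inequality,
\begin{equation}\label{e:last}
 \frac{Z_G(\lambda)}{\mathcal B(G,\lambda)}\le\sum_x\lambda_w(x)\prod_{v\in N(w)}\frac{R_v(x)}{e_{wv}}\le\prod_{v\in N(w)}\frac{\|R_v\|}{e_{wv}}\le1.
\end{equation}
This proves \eqref{e:main}.

\subsection{Equality}

Both sides of \eqref{e:main} are multiplicative over components and homogeneous of degree one in each $\lambda_v$. So the stated condition implies equality.

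For the converse, assume that $|\Omega|\ge2$ and $0<t_x<1$ for all $x$. Then $H$ is invertible. Indeed, if $Hz=0$ and $s=\sum_xz_x$, then $z_x=s/(1-t_x)$ for all $x$. Since $\sum_x1/(1-t_x)>1$, summing gives $s=0$, and so $z=0$.

We use induction again, and may assume that $G$ is connected. If equality holds in \eqref{e:main}, then it holds for each $(G-w,\lambda^x)$, throughout \eqref{e:last}, and in every application of Lemma~\ref{l:norm}. Case~2 applies that lemma with $n=b-1<\Delta$, so it cannot occur. Thus $N(w)$ is independent. By Case~1, every vertex $u$ at distance two from $w$ has $d_u=\Delta$ and $\lambda_u$ proportional to $\lambda_w$.

If there is no such $u$, then $G$ is a star with centre $w$. Equality in \eqref{e:last} makes the vectors $R_v=\sum_y\lambda_v(y)H_y$ proportional. As $H$ is invertible, the weights of the leaves are proportional.

Otherwise fix such a $u$. By induction, its component in $G-w$ is complete bipartite. One side is $N(u)$, which has size $\Delta$ and contains some $v\in N(w)$. Let $v'\in N(u)$. By induction, $\lambda_{v'}^x$ is proportional to $\lambda_vH_x$ for every $x$. Distinct rows of $H$ are not proportional, so $\lambda^x_{v'}$ depends on $x$. Hence $v'\in N(w)$, and $\lambda_{v'}$ is proportional to $\lambda_v$. It follows that $N(u)=N(w)$. Therefore $G$ is complete bipartite, with proportional weights on each side. \qed

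\section{Counterexamples to Conjecture \ref{c:sssz}}

\subsection{Regular graphs: proof of Theorem \ref{t:sssz}}

On $3$-colourable graphs, an antiferromagnetic model can simulate a sufficiently weak ferromagnetic one at a cost of a factor $3$ per vertex. We simulate about $d/5$ independent critical Ising models. Each of them contributes a factor of order $d^{1/4}$ to both of the graphs that we compare. After normalization this favours the graph with fewer vertices, and the gain outweighs the factor $3$.

\subsubsection*{The model}
Let $N=\lfloor d/5\rfloor$ and $\omega=e^{-1/5}$. For $x,y\in\{-1,1\}^N$ put $W(x,y)=\exp(\langle x,y\rangle/d)$, so that $\omega\le W(x,y)\le\omega^{-1}$. On $\Omega=[3]\times\{-1,1\}^N$ define
\[
 H\big((i,x),(j,y)\big)=\begin{cases}W(x,y)&\text{if }i\ne j,\\ 3\omega-2W(x,y)&\text{if }i=j.\end{cases}
\]
The entries are positive because $e^{2/5}<3/2$. In matrix form,
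\[
 H=\omega J-(3I_3-J_3)\otimes(W-\omega J).
\]
The matrix $3I_3-J_3$ is positive semidefinite. So is $W-\omega J$, by the Schur product theorem and the expansion
\[
 W(x,y)-\omega=(1-\omega)+\sum_{k\ge1}\frac{\langle x,y\rangle^k}{k!\,d^k}.
\]
Thus $H$ is a rank-one matrix minus a positive semidefinite matrix, and so it is antiferromagnetic.

Since $W\ge\omega$, we always have $H((i,x),(j,y))\le W(x,y)$. This gives the first inequality below. Fixing the first coordinates to be a proper $3$-colouring gives the second.
\begin{equation}\label{e:sim}
 \hom(K_{d,d},H)\le3^{2d}\hom(K_{d,d},W),\qquad
 \hom(G,H)\ge\hom(G,W)\quad\text{if }\chi(G)\le3.
\end{equation}
The kernel $W$ is a product over the $N$ coordinates. So for every graph $F$,
\begin{equation}\label{e:prod}
 \hom(F,W)=\big(2^{|V(F)|}\,\mathcal I(F)\big)^N,\qquad
 \mathcal I(F):=\E\exp\Big(\frac1d\sum_{uv\in E(F)}\sigma_u\sigma_v\Big),
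\end{equation}
where the $\sigma_v$ are independent uniform signs.

\subsubsection*{The graph}
Let $m$ be the even integer with $0\le2m-d\le3$. Split each part of $K_{m,m,m}$ into two halves, and pair up the six halves so that paired halves lie in different parts. This exhibits a spanning subgraph made of three disjoint copies of $K_{m/2,m/2}$. For large $d$ that subgraph contains $2m-d$ edge-disjoint perfect matchings. Delete them from $K_{m,m,m}$ to obtain $G$. Then $G$ is $d$-regular and $3$-colourable, and it has $3m=3d/2+O(1)$ vertices.

\begin{lemma}\label{l:ising}
There are absolute constants $c_1,C_1>0$ such that, for all large $d$,
\[
 \mathcal I(K_{d,d})\le C_1d^{1/4}\qquad\text{and}\qquad\mathcal I(G)\ge c_1d^{1/4}.
\]
\end{lemma}

\begin{proof}
This is the usual computation for a critical mean-field Ising model. For $|z|\le1$ let
\[
 \iota(z)=\tfrac12\big((1+z)\log(1+z)+(1-z)\log(1-z)\big)=\sum_{j\ge1}\frac{z^{2j}}{2j(2j-1)}.
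\]
Then $z^2/2+z^4/12\le\iota(z)\le z^2/2+z^4$. Let $S$ be a sum of $k$ independent uniform signs, and let $s$ be a possible value of $S$. The Chernoff bound gives $\Pr(S=s)\le e^{-k\iota(s/k)}$. Stirling's formula gives $\Pr(S=s)=\Theta(k^{-1/2})e^{-k\iota(s/k)}$, uniformly for $|s|\le k/2$.

Take $k=d$ and use $\cosh z\le e^{z^2/2}$. Treating $|s|\le d/2$ and $|s|>d/2$ separately, we get
\[
 \mathcal I(K_{d,d})=\E\big[\cosh(S/d)^d\big]\le\E\, e^{S^2/(2d)}
 \le O(d^{-1/2})\sum_{s\in\mathbb Z}e^{-s^4/(12d^3)}+(d+1)e^{-d/192}=O(d^{1/4}).
\]

We deleted at most $9m/2\le3d$ edges, so $\mathcal I(G)\ge e^{-3}\mathcal I(K_{m,m,m})$. Moreover,
\[
 \mathcal I(K_{m,m,m})=\E\exp\big((S_1S_2+S_1S_3+S_2S_3)/d\big),
\]
where the $S_i$ are independent sums of $m$ signs. Keep only the triples of even values $(s_1,s_2,s_3)$ with $0\le s_1\le m^{3/4}$ and $s_2,s_3\in[s_1,s_1+\sqrt m]$. There are $\Theta(m^{7/4})$ such triples. Since $s_i^4/m^3\le16$, each has probability $\Theta(m^{-3/2})\exp(-\sum_is_i^2/(2m))$. As $d\le2m$ and $s_i\ge0$,
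\[
 \frac1d\sum_{i<j}s_is_j-\frac1{2m}\sum_is_i^2\ge-\frac1{4m}\sum_{i<j}(s_i-s_j)^2\ge-\frac34.
\]
So $\mathcal I(K_{m,m,m})$ is at least a constant times $m^{7/4-3/2}=m^{1/4}$.
\end{proof}

By \eqref{e:sim}, \eqref{e:prod} and Lemma~\ref{l:ising},
\[
 \frac{\hom(G,H)^{1/(3m)}}{\hom(K_{d,d},H)^{1/(2d)}}\ge\frac13\cdot\frac{(c_1d^{1/4})^{N/(3m)}}{(C_1d^{1/4})^{N/(2d)}}.
\]
Here $N/(3m)=2/15+O(1/d)$ and $N/(2d)=1/10+O(1/d)$. Since $\frac14(\frac2{15}-\frac1{10})=\frac1{120}$, the right-hand side is $\Theta(d^{1/120})$. This proves Theorem~\ref{t:sssz}. \qed

\subsection{A six-vertex example}

The irregular inequality \eqref{e:sssz} also fails for a second reason: a model can force vertices of different degrees to use different spins.

\begin{proposition}\label{p:small}
Let $G$ be a triangle with one pendant edge attached to one vertex and two pendant edges attached to another. Then \eqref{e:sssz} fails for some antiferromagnetic $H$.
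\end{proposition}

\begin{proof}
Let $z_1=0$, and let $z_2,z_3,z_4\in\mathbb R^2$ have squared length $1/2$ and pairwise inner products $-\rho$, where $\rho=1/4$. Let $M$ be a large integer. For each $(i,s)\in[4]\times\{-1,1\}$ take $M^{16-i^2}$ spins of type $(i,s)$. Let the entry of $H$ between spins of types $(i,s)$ and $(j,s')$ be
\[
 M^{2i+2j}\big(1-ss'\langle z_i,z_j\rangle\big)>0.
\]
Again $H$ is a rank-one matrix minus a positive semidefinite matrix, so it is antiferromagnetic.

A vertex of degree $k\in[4]$ that receives type $(i,s)$ contributes the factor $M^{16-i^2+2ik}=M^{16+k^2-(i-k)^2}$. So if all degrees of a fixed graph $F$ lie in $[4]$, then as $M\to\infty$,
\[
 \hom(F,H)=(\tau(F)+o(1))\prod_{v}2M^{16+d_v^2},\qquad
 \tau(F):=\E\prod_{uv\in E(F)}\big(1-\sigma_u\sigma_v\langle z_{d_u},z_{d_v}\rangle\big),
\]
with independent uniform signs $\sigma_v$. The prefactors cancel between the two sides of \eqref{e:sssz}.

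On expanding the product defining $\tau$, only subgraphs with all degrees even survive. The triangle of $G$ has degrees $2,3,4$, so $\tau(G)=1+\rho^3$. Likewise $\tau(K_{1,3})=\tau(K_{1,4})=1$, and
\[
 \tau(K_{2,3})=1+3\rho^4,\qquad\tau(K_{2,4})=1+6\rho^4+\rho^8,\qquad\tau(K_{3,4})=1+18\rho^4+24\rho^6+21\rho^8.
\]
Therefore
\[
 \frac{\log\tau(K_{2,3})}6+\frac{\log\tau(K_{2,4})}8+\frac{\log\tau(K_{3,4})}{12}
 \le\frac{11}4\rho^4+2\rho^6+\frac{15}8\rho^8<\frac3{256}<\frac1{65}\le\log\tau(G).
\]
So \eqref{e:sssz} fails for large $M$.
\end{proof}

\section{The double cover: proof of Theorem \ref{t:zhao}}

We build a bipartite block that can be in an ordered or a disordered phase, and we join copies of it in a ring. The links force neighbouring blocks into the same phase, but pass on only a limited amount of information about colours. A ring of three blocks then has two global phases, and two disjoint such rings have four. The double cover is a single ring of six blocks and has only two. The use of a mean-field Potts model at its first-order transition as a gadget goes back to Goldberg and Jerrum \cite{GJ}, in the setting of computational hardness.

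Fix $q\ge3$ and $\kappa=1-e^{-\beta}\in(0,1]$. Let $H=J-\kappa I$ and write $Z(F)=Z_F^q(\beta)$. In this section $\|\cdot\|$ is the Euclidean norm.

We use one classical fact about the Curie--Weiss--Potts model; see \cite{EW} or \cite[Theorem~3.1]{CET}. For probability vectors $\alpha$ on $[q]$ let
\[
 \Psi_b(\alpha)=\frac b2\|\alpha\|^2-\sum_{i=1}^q\alpha_i\log\alpha_i,\qquad\text{and put}\qquad b_c=\frac{2(q-1)}{q-2}\log(q-1).
\]
\emph{The function $\Psi_{b_c}$ has exactly $q+1$ global maximizers. They are the uniform vector $f_0$ and the vectors $f_1,\dots,f_q$, where $f_s$ has entry $\frac{q-1}q$ at $s$ and entries $\frac1{q(q-1)}$ elsewhere.}

\subsection{The block}

For even $\ell\ge2$ we have
\[
 H^\ell=\kappa^\ell I+\frac{(q-\kappa)^\ell-\kappa^\ell}q\,J.
\]
Since $q-\kappa>\kappa$, the ratio of a diagonal entry of $H^\ell$ to an off-diagonal entry is $e^{\gamma_\ell}$, where $\gamma_\ell>0$ and $\gamma_\ell\to0$ as $\ell\to\infty$. Fix a desired girth $g\ge3$. The set
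\[
 \Gamma=\{j\gamma_\ell:\ j\ge1,\ \ell\ge g\text{ even}\}
\]
is dense in $(0,\infty)$.

A \emph{block} consists of $r$ vertices called \emph{hubs}, with each pair of hubs joined by $j$ paths of even length $\ell\ge g$. All these paths are internally disjoint. A block is connected and bipartite, and its hubs lie on one side.

Consider the Gibbs measure of $H$ on a block, and let $\alpha$ be the vector of colour frequencies among the hubs. Summing over the interior vertices of the paths shows that a colouring of the hubs has probability proportional to
\[
 \exp\Big(j\gamma_\ell\sum_i\binom{r\alpha_i}2\Big),\quad\text{and hence to}\quad\exp\big(rb\|\alpha\|^2/2\big),\qquad\text{where }b=rj\gamma_\ell.
\]

\begin{lemma}\label{l:block}
Let $D\ge1$, and let $(\pi_0,\dots,\pi_q)$ be a positive probability vector with $\pi_1=\dots=\pi_q$. There is a sequence of blocks along which the joint law of the colours of the first $2D$ hubs converges to $\sum_{s=0}^q\pi_sf_s^{\otimes2D}$.
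\end{lemma}

\begin{proof}
First consider the law on $[q]^r$ proportional to $\exp(rb\|\alpha\|^2/2)$ for an arbitrary real $b$. There are $r^{O(1)}$ possible vectors $\alpha$. By Stirling's formula, the total weight of a given $\alpha$ is $\exp(r\Psi_b(\alpha)+O(\log r))$, uniformly in $\alpha$ and $b$. Each $f_s$ lies in the interior of the simplex and is within $O(1/r)$ of a possible $\alpha$.

Let $\Psi^*=\max\Psi_{b_c}$. Fix $\theta$ with $\|f_0\|^2<\theta<\|f_1\|^2$, and let $A$ be the event $\|\alpha\|^2>\theta$. At $b=b_c+r^{-1/2}$, the complement of $A$ has weight at most
\[
 \exp\big(r\Psi^*+\sqrt r\,\theta/2+O(\log r)\big).
\]
A possible $\alpha$ nearest to $f_1$ has weight $\exp(r\Psi^*+\sqrt r\,\|f_1\|^2/2+O(\log r))$. Hence $\Pr(A)\to1$ as $r\to\infty$. At $b=b_c-r^{-1/2}$, the same comparison between $A$ and a point nearest to $f_0$ gives $\Pr(A)\to0$.

For fixed $r$, the probability of $A$ is continuous in $b$. By the intermediate value theorem and the density of $\Gamma$, we can choose $b_r$ with
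\[
 |b_r-b_c|\le r^{-1/2},\qquad b_r/r\in\Gamma,\qquad\Pr(A)\to1-\pi_0.
\]
The second condition means that the law is realized by a block.

Since $\Psi_{b_r}\to\Psi_{b_c}$ uniformly, the distance from $\alpha$ to $\{f_0,\dots,f_q\}$ tends to zero in probability. By the limit of $\Pr(A)$ and the symmetry between colours, $\alpha$ converges in law to $\sum_s\pi_s\delta_{f_s}$. Given $\alpha$, the colours of the first $2D$ hubs are a sample without replacement from the $r$ hub colours. Their conditional law is therefore $\alpha^{\otimes2D}$ up to an error $O(D^2/r)$ in total variation.
\end{proof}

\subsection{The ring}

In a block $B$, call the first $D$ hubs \emph{inputs} and the next $D$ hubs \emph{outputs}. For $L\ge3$, form $R_L$ from $L$ copies of $B$ in cyclic order, by joining the $i$th output of each copy to the $i$th input of the next copy for every $i\in[D]$.

The graph $R_L$ is connected. The added edges form a matching, so every cycle contains one of the paths of length $\ell$. Thus the girth is at least $g$.

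The double cover of $B$ consists of two copies of $B$, one with all its hubs in layer $0$ and one with all its hubs in layer $1$. The added edges switch layers. Going round three blocks therefore ends in the opposite layer, and so
\begin{equation}\label{e:cover}
 R_3\times K_2\cong R_6.
\end{equation}

The ratio $Z(R_L)/Z(B)^L$ is the expected product of the weights of the added edges when the $L$ blocks are coloured independently from their Gibbs measures. It is a continuous function of the joint law of the inputs and outputs of $B$. Along the sequence of Lemma~\ref{l:block} we obtain
\begin{equation}\label{e:trace}
 \frac{Z(R_L)}{Z(B)^L}\longrightarrow\operatorname{tr}Q^L,\qquad
 Q(s,s')=\sqrt{\pi_s\pi_{s'}}\,\big(1-\kappa\langle f_s,f_{s'}\rangle\big)^D\quad(0\le s,s'\le q).
\end{equation}

We have $\langle f_0,f_s\rangle=1/q$ for all $s$. Also $f_1+\dots+f_q$ is the all-ones vector, so $\|f_1\|^2+(q-1)\langle f_1,f_2\rangle=1$. Since $1/q<\|f_1\|^2<1$, the numbers
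\[
 h_-=1-\kappa\|f_1\|^2,\qquad h_0=1-\kappa/q,\qquad h_+=1-\kappa\langle f_1,f_2\rangle
\]
satisfy $0<h_-<h_0<h_+$. For each $D$, choose $\pi$ so that $(q-1)\pi_1h_+^D=\pi_0h_0^D$, and let $\widehat Q=Q/(\pi_0h_0^D)$. For distinct $s,s'\in[q]$,
\[
 \widehat Q(0,0)=1,\qquad\widehat Q(s,s')=\frac1{q-1},\qquad
 \widehat Q(0,s)=\frac{(h_0/h_+)^{D/2}}{\sqrt{q-1}},\qquad\widehat Q(s,s)=\frac{(h_-/h_+)^D}{q-1}.
\]
As $D\to\infty$, the matrix $\widehat Q$ tends to $(1)\oplus\frac1{q-1}(J_q-I_q)$. The eigenvalues of this limit are $1$, with multiplicity two, and $-1/(q-1)$, with multiplicity $q-1$. Hence
\[
 \frac{(\operatorname{tr}Q^3)^2}{\operatorname{tr}Q^6}\longrightarrow
 \frac{\big(2-(q-1)^{-2}\big)^2}{2+(q-1)^{-5}}\ge\frac{(7/4)^2}{65/32}=\frac{98}{65}>\frac32.
\]
Fix $D$ for which the left-hand side exceeds $3/2$. Then take $B$ far enough along the sequence of Lemma~\ref{l:block}. By \eqref{e:cover} and \eqref{e:trace}, the graph $G=R_3$ satisfies $Z(G)^2>\frac32Z(G\times K_2)$. \qed

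\section{The internal energy, and remaining questions}

Let $U_G^q(\beta)=-|V(G)|^{-1}\frac{d}{d\beta}\log Z^q_G(\beta)$ be the expected number of monochromatic edges per vertex. Conjecture~1 of \cite{DJPR} predicts that $U^q_{K_{d,d}}(\beta)\le U_G^q(\beta)\le U^q_{K_{d+1}}(\beta)$ for all $d$-regular $G$, all $q\ge2$ and all $\beta>0$. The first inequality is false in general.

\begin{proposition}\label{p:energy}
Let $q\ge3$, $m\ge2$ and $d=(q-1)m$. Let $G$ be the complete $q$-partite graph with parts of size $m$, which is $d$-regular. Then $U_G^q(\beta)<U^q_{K_{d,d}}(\beta)$ for all sufficiently large finite $\beta$.
\end{proposition}

\begin{proof}
Suppose that a $q$-colouring of $G$ has exactly one monochromatic edge $uv$. Every other vertex is adjacent to $u$ or to $v$, so $G-u-v$ is properly coloured with $q-1$ colours. This is impossible, because $G-u-v$ contains $K_q$. Since $G$ has a proper $q$-colouring, it follows that $U^q_G(\beta)=O(e^{-2\beta})$ as $\beta\to\infty$.

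In $K_{d,d}$, give both ends of one edge colour $3$, and give the rest of the two sides colours $1$ and $2$ respectively. This colouring has exactly one monochromatic edge, so $U^q_{K_{d,d}}(\beta)=\Theta(e^{-\beta})$.
\end{proof}

These examples have $q\le d$. We do not settle the first energy inequality for $q\ge d+1$ (see \cite[Conjecture~4]{DJPR}), nor the second energy inequality. Our regular counterexamples to Conjecture~\ref{c:sssz} need large $d$ and exponentially many spins. We do not know the smallest degree in which the regular case fails, or whether it fails for cubic graphs.

\end{document}
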